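\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\texp}{\tau_{\rm exp}}

\title{Exact dynamic scaling of Ising systems with opposite boundaries at first-order transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the dynamic finite-size scaling of the two-dimensional Ising model at its magnetic first-order transition, when opposite fixed boundaries force an interface across an $L\times L$ system. For the continuous-time Metropolis and heat-bath dynamics, at every $T<T_c$, we prove that the integrated autocorrelation time of the magnetization and the inverse spectral gap are both of order $L^3$. The dynamic exponent is therefore exactly $z=3$, in place of the numerical estimate $z=2.77(4)$. We also prove that, at fixed $hL^2$, the magnetization converges on this time scale to a reflected Brownian motion with drift. This gives the static and dynamic scaling functions explicitly.
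\end{abstract}

\section{Introduction}

At a first-order transition (FOT) the discontinuities of the infinite system are rounded in any finite sample, and the rounding obeys finite-size scaling laws \cite{PF,PVreview}. Even the form of these laws can change with the boundary conditions, most visibly for a relaxational dynamics. With periodic or open boundaries, a reversal of the magnetization requires the creation of interfaces, and takes a time exponential in the size $L$ \cite{CGMS,PV}. When the boundaries themselves impose an interface there is no barrier to cross, and a power law $\tau\sim L^z$ is expected.

Fontana \cite{Fontana} studied this situation in the two-dimensional (2D) Ising model with opposite fixed boundary conditions (OFBC). His simulations showed that the equilibrium magnetization is a function of $r_1=hL^2$, and gave $z=2.77(4)$ from sizes $15\le L\le100$. For Potts slabs with mixed boundaries, Panagopoulos and Vicari \cite{PanV} had found $z=3.0(1)$. Ising interfaces have also been modeled as diffusing particles \cite{BBB}, and in Ref.~\cite{MT} as Brownian motions with drift and reflecting ends. In those works the diffusion is an assumption, tested numerically.

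Rigorous results on interface relaxation at positive temperature are less precise. Sharp exponents are known for solid-on-solid approximations \cite{CMT}. For the Ising model, the quasi-polynomial mixing bound of Ref.~\cite{LMST} was recently improved by Ganguly and Gheissari \cite{GG} to $L^{C}$, with an unspecified exponent $C$, for plus and for diagonal Dobrushin boundaries. We know of no earlier proof of a value of $z$ for OFBC.

Here we prove that $z=3$ at all $T<T_c$, with upper and lower bounds that differ by a constant factor. We then derive the whole dynamic finite-size scaling (DFSS) limit from the spin dynamics. The main step is the upper bound on $\tau$. It rests on an exact identity, which expresses the magnetization next to the walls through single spin flips, and on a correlation inequality that carries this information from the walls into the bulk.

Sec.~\ref{model} defines the model and lists the known results that we use. Sec.~\ref{equilibrium} treats the equilibrium behavior. The two main theorems are stated and proved in Sec.~\ref{dynamic}, and Sec.~\ref{conclusions} contains our conclusions. The contour estimates are proved in Appendix~\ref{app}.

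\section{The Ising model with opposite boundaries}\label{model}

The lattice is the cylinder $\Lambda=\{1,\dots,L\}\times\mathbb Z_L$, with sites $x=(j,y)$. We impose OFBC by freezing $s_x=-1$ for $j\le0$ and $s_x=+1$ for $j\ge L+1$. The columns $0$ and $L+1$ are called the walls. The hamiltonian and the magnetization density are
\begin{equation}
H=-\sum_{\av{x,x'}}s_xs_{x'}-h\sum_{x\in\Lambda}s_x,\qquad M=\frac1{L^2}\sum_{x\in\Lambda}s_x .
\end{equation}
We fix $\beta=1/T>\beta_c=\frac12\ln(1+\sqrt2)$ and $r_1=hL^2$, and take $L$ large. We write
\begin{equation}
m_0=[1-\sinh^{-4}(2\beta)]^{1/8},\qquad \kappa=2+\beta^{-1}\ln\tanh\beta,\qquad \omega=\beta m_0r_1 ,
\end{equation}
where $m_0$ is the spontaneous magnetization and $\kappa$ the interface tension. Gibbs averages and covariances are denoted by $\av f$ and $\av{f;g}$. Constants $c,C>0$ do not depend on $L$ and may change from line to line. A quantity is \emph{negligible} if it is $O(L^{-p})$ for every $p$.

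The spin at $x$ flips at rate $w_x=\min(1,e^{-\beta\Delta H})$ (Metropolis) or $w_x=(1+e^{\beta\Delta H})^{-1}$ (heat bath), so that a unit of time corresponds to a sweep in random order. Let $P_t$ be the semigroup and $s^x$ the configuration flipped at $x$. With $\nabla_xf=f(s^x)-f(s)$, the Dirichlet form is
\begin{equation}
\cE(f,g)=\frac12\sum_x\av{w_x\nabla_xf\,\nabla_xg},\qquad c\le w_x\le1 .
\end{equation}
The equilibrium autocorrelation function and the integrated autocorrelation time are
\begin{equation}
\Gamma(t)=\av{M;P_tM},\qquad \tau(r_1,L)=\int_0^\infty\frac{\Gamma(t)}{\Gamma(0)}\,dt .
\end{equation}
The inverse spectral gap is denoted by $\texp(r_1,L)$, and $\tau\le\texp$ by the spectral theorem. Since $r_1$ is fixed, the Gibbs probabilities and the rates are within constant factors of their values at $h=0$. Hence so is $\texp$.

We run all evolutions with the same randomness. Each site has two Poisson clocks of rate one, with uniform marks in $[0,1]$. When the first (second) clock rings, a minus (plus) spin is reversed if the mark is below its flip rate. This coupling preserves the pointwise order of configurations, also when the larger configuration has a larger field or larger frozen spins.

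We use the Griffiths and FKG inequalities and the Fortuin--Kasteleyn (FK) representation \cite{FV,Grimmett}, together with two published results.
\begin{itemize}
\item[(I)] Let $\tanh\beta^*=e^{-2\beta}$. There is a norm $\|\cdot\|$ on $\mathbb R^2$, with the lattice symmetries and a strictly convex unit ball, such that on $\mathbb Z^2$ one has $\av{s_0s_v}_{\beta^*}\le e^{-\|v\|}$ and $-n^{-1}\ln\av{s_0s_{(0,n)}}_{\beta^*}\to\|(0,1)\|=\beta\kappa$ \cite{MW,PfV,CIV}.
\item[(II)] For $\beta>\beta_c$ and $h=0$, the heat-bath dynamics in an $\ell\times\ell$ square with plus boundary has mixing time, and hence inverse gap, at most $\ell^{C\ln\ell}$ \cite{LMST}.
\end{itemize}
Result (II) is needed only for the scaling functions, not for the value of $z$.

\section{Equilibrium behavior with an interface}\label{equilibrium}

\subsection{Contours and position of the interface}

Draw the same diagonal in every plaquette, with zero coupling. For walls at distance $n$, let $G_n$ be the graph dual to the triangulated cylinder; our system has $n=L+1$. The vertices of $G_n$ are the triangles. Its edges cross the diagonals, with weight $1$, and the bonds not lying in a wall, with weight $e^{-2\beta}$. The edges that separate opposite spins form vertex-disjoint cycles, called contours.

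If the left wall is minus and the right wall has either sign, spin configurations correspond bijectively to families of disjoint cycles. The right wall is plus exactly when an odd number of contours wind around the cylinder. At $h=0$ the Boltzmann weight is proportional to the product $W$ of the edge weights.

The \emph{interface} $\gamma$ is the rightmost winding contour. It is the outer boundary of the plus cluster of the right wall, where clusters may use the diagonals. If $A$ is the number of sites with $j\ge1$ on its left, we set
\begin{equation}
U=1-2A/L^2\in[-1,1].
\end{equation}
This is an increasing function of the spins. Translating a configuration by $k$ columns to the right lowers $U$ by $2k/L$.

For a subgraph $G\subset G_{L+1}$, let $Z(G)$ be the total weight of the families of disjoint cycles in $G$, and $\mathbb P_G$ the corresponding probability measure. For a self-avoiding path or a cycle $\lambda\subset G$ define
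\begin{equation}
q_G(\lambda)=W(\lambda)\,Z(G\setminus\lambda)/Z(G),
\end{equation}
where $G\setminus\lambda$ is obtained by deleting the vertices of $\lambda$. For a cycle, this is the $\mathbb P_G$-probability that $\lambda$ is a contour. Finally, let $\zeta_n=Z_n^{-+}/Z_n^{--}$ be the ratio of the zero-field partition functions with opposite and with equal walls at distance $n$.

\begin{lemma}\label{contours}
The following bounds hold uniformly in $G\subset G_{L+1}$.
\begin{itemize}
\item[(a)] If $\lambda\subset G'\subset G$, then $q_G(\lambda)\le q_{G'}(\lambda)$.
\item[(b)] The sum of $q_G$ over the cycles of length at least $\ell$ through a given vertex is at most $Ce^{-c\ell}$.
\item[(c)] For $\delta>0$, the sum of $q_G$ over the winding cycles of horizontal width at least $\delta L$ is at most $e^{-(\beta\kappa+c_\delta)L}$ for large $L$, with $c_\delta>0$.
\item[(d)] $\zeta_{L+1}\ge e^{-\beta\kappa L-o(L)}$.
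\end{itemize}
\end{lemma}

These estimates are of a standard type and are proved in Appendix~\ref{app}.

\subsection{Magnetization profile and static scaling function}

\begin{proposition}\label{static}
\begin{itemize}
\item[(a)] For every $\delta>0$, outside an event of negligible probability, $\gamma$ is the only winding contour, its length is at most $CL$, its width is at most $\delta L$, and all other contours have length at most $\ln^2L$.
\item[(b)] $M-m_0U\to0$ in mean square, and $U$ converges in law to the density
\begin{equation}
\rho(u)=\frac{\omega\,e^{\omega u}}{2\sinh\omega},\qquad -1\le u\le1 .
\end{equation}
\item[(c)] Let $h=0$ and $m_j=\av{s_{(j,y)}}$. Uniformly over the columns in $[L/5,4L/5]$, we have $m_j=m_0(2j/L-1)+o(1)$, and $\av{s_x;s_{x'}}\ge c$ for any two sites in these columns.
\end{itemize}
\end{proposition}

In particular, the scaling function measured in Ref.~\cite{Fontana} is the Langevin function, as one expects for a freely moving interface:
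\begin{equation}\label{langevin}
\av M/m_0\to g_m(r_1)=\coth\omega-1/\omega .
\end{equation}

\begin{proof}
\emph{A single interface.} Take first $h=0$, and let $S(G)$ be the sum of $q_G$ over the winding cycles. They have length at least $L$, so $S(G)=O(e^{-cL})$ by Lemma~\ref{contours}(b). Given that $\gamma$ is a contour, the other contours have law $\mathbb P_{G\setminus\gamma}$. Thus $\gamma$ is the only winding contour with probability $q_G(\gamma)[1-O(e^{-cL})]$, while two or more winding contours occur with probability $S(G)\,O(e^{-cL})$. An odd number of them has probability $\zeta_n/(1+\zeta_n)$ in $G_n$, whence
\begin{equation}\label{zetaS}
\zeta_n=S(G_n)[1+O(e^{-cL})],\qquad n\le L+1 .
\end{equation}

It follows that, up to $O(e^{-cL})$ in total variation, the Gibbs measure can be sampled in two steps. First draw $\gamma$ with probability $q_G(\gamma)/S(G)$, where $G=G_{L+1}$. Then freeze the corners of the triangles visited by $\gamma$, minus on its left and plus on its right, and sample the two remaining regions $\Lambda_-$ and $\Lambda_+$ independently, with minus and plus boundary. We use this description from now on.

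The second step is $\mathbb P_{G\setminus\gamma}$ conditioned on an event of probability $1-O(e^{-cL})$. Therefore, for every vertex $v$,
\begin{equation}\label{tail}
{\rm Prob}(\text{another contour of length}\ge\ell\text{ visits }v\mid\gamma)\le Ce^{-c\ell}.
\end{equation}
Together with \eqref{zetaS} and Lemma~\ref{contours}(b)--(d), this gives (a). A field $h=r_1/L^2$ reweights both steps by bounded factors, so (a) and \eqref{tail} remain valid.

\emph{Position of the interface.} Let $h=0$. If each wall is treated as a single free spin, the correlation of the two walls is $(1-\zeta_n)/(1+\zeta_n)$. Give infinite strength to the vertical bonds of every $k$-th column. By Griffiths' inequality this increases the correlation, so that
\begin{equation}
\frac{1-\zeta_n}{1+\zeta_n}\le\Big(\frac{1-\zeta_k}{1+\zeta_k}\Big)^{\lfloor n/k\rfloor},
\qquad\text{hence}\qquad \zeta_n\ge[1-o(1)]\lfloor n/k\rfloor\,\zeta_k .
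\end{equation}
By Lemma~\ref{contours}(a) and \eqref{zetaS}, the probability that $\gamma$ lies between two given columns at distance $k$ is at most
\begin{equation}
\frac{S(G_k)}{S(G_{L+1})}\le\frac{1+o(1)}{\lfloor(L+1)/k\rfloor}.
\end{equation}
This includes the windows adjacent to a wall. The width of $\gamma$ is $o(L)$, so any limit law of $X=(1-U)/2$ gives mass at most $l+O(l^2)$ to an interval of length $l$. Such a law has density at most one on $[0,1]$, and is therefore uniform.

\emph{The two phases.} Let $R\subset\Lambda_+$ be a square containing $x$, and let $\ell$ be the distance from $x$ to $\Lambda_+\setminus R$. With or without the field,
\begin{equation}\label{mixing}
0\le\av{s_x}^+_R-\av{s_x}^+_{\Lambda_+}\le Ce^{-c\ell}.
\end{equation}
The first inequality is FKG. For the second, reveal the spins of $\Lambda_+\setminus R$, the minus clusters that meet this set, and their boundaries. The unrevealed sites form a subset of $R$ with plus boundary. Unless $x$ belongs to a revealed minus cluster, its conditional mean is thus at least $\av{s_x}_R^+$. The exceptional event requires a contour of length at least $\ell$ around $x$, or a second winding contour, and has probability at most $Ce^{-c\ell}$ by \eqref{tail}. The same argument applies in $\Lambda_-$.

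At $h=0$, eq.~\eqref{mixing} shows that $\av{s_x\mid\gamma}\to\pm m_0$ for sites of $\Lambda_\pm$ far from $\gamma$ and from the walls. For two such sites of $\Lambda_+$, far from each other, FKG bounds $\av{(1+s_x)(1+s_{x'})\mid\gamma}$ above by its value in two disjoint plus squares. Their conditional covariance therefore tends to zero, and likewise in $\Lambda_-$. Hence $M-m_0U\to0$ in mean square. Reweighting by $e^{\beta r_1M}$ proves (b).

Finally, at $h=0$ a site in column $aL$ has conditional mean $m_0\,{\rm sign}(a-X)+o(1)$ in probability. This gives the profile in (c). Conditional covariances are nonnegative by FKG, so for sites in columns $aL\le a'L$ we get $\av{s_x;s_{x'}}\ge4m_0^2\,a(1-a')-o(1)$.
\end{proof}

\section{Dynamic scaling behavior with an interface}\label{dynamic}

\subsection{Time scale and scaling limit}

The interface has of order $L$ active sites, and each flip changes $U$ by an amount of order $L^{-2}$. This suggests a diffusion coefficient of order $L^{-3}$, in agreement with the picture of a finite interface mobility \cite{Spohn,BBB}. The difficulty is to show that successive flips do not cancel to leading order.

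\begin{theorem}\label{exponent}
For every $\beta>\beta_c$ and $r_1\in\mathbb R$, and for both dynamics, there are $c,C>0$ such that for all large $L$
\begin{equation}
cL^3\le\tau(r_1,L)\le\texp(r_1,L)\le CL^3 .
\end{equation}
\end{theorem}

We take $\tau(L)\equiv\tau(0,L)$ as the unit of time and define $r_2=t/\tau(L)$. For $u\in[-1,1]$, let $\xi^u$ be the step configuration that is minus on the first $\lfloor L(1-u)/2\rfloor$ columns and plus on the others. Thus $\xi^{-1}$ is all minus and $\xi^{1}$ is all plus. Let $Y$ be the diffusion on $[-1,1]$ with reflecting ends and generator
\begin{equation}\label{generator}
\frac25\Big(\frac{d^2}{du^2}+\omega\frac d{du}\Big).
\end{equation}

\begin{theorem}\label{dfss}
Let $L\to\infty$ at fixed $\beta>\beta_c$ and $r_1$.
\begin{itemize}
\item[(a)] In equilibrium, the process $r_2\mapsto M(r_2\tau(L))/m_0$ converges to the stationary diffusion $Y$ in the sense of finite-dimensional distributions.
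\item[(b)] If the system starts from $\xi^u$ and $r_2>0$, the mean of $M(r_2\tau(L))/m_0$ converges to $\E[Y(r_2)\mid Y(0)=u]$, uniformly in $u$.
\end{itemize}
\end{theorem}

\subsection{Lower bound on the autocorrelation time}

We use $U$ as a test function. Test functions built from contours were used for plus boundaries in Ref.~\cite{BM}.

\begin{lemma}\label{energy}
For $p=2,4$,
\begin{equation}
\Big\langle\sum_x|\nabla_xU|^p\Big\rangle\le CL^{1-2p},\qquad
\Big\langle\Big(\sum_x|\nabla_xU|^2\Big)^2\Big\rangle\le CL^{-6}.
\end{equation}
\end{lemma}

\begin{proof}
A flip changes the Gibbs weight by a bounded factor. At a negligible cost we may thus assume that $s$ and all the $s^x$ have the properties in Proposition~\ref{static}(a). Let $\gamma$ and $\gamma'$ be the interfaces of $s$ and $s^x$.

The flip changes only the six dual edges of the hexagon around $x$. Contours that do not touch this hexagon are unchanged, so $\gamma\ne\gamma'$ only if both touch it. Let $\ell_x(s)$ be the total length of the non-winding contours of $s$ that touch it. An edge of $\gamma\setminus\gamma'$ belongs to the hexagon, or to a non-winding contour of $s^x$ touching the hexagon. The same holds with the roles exchanged. Hence the symmetric difference of $\gamma$ and $\gamma'$ lies in a connected set of at most $n=6+\ell_x(s)+\ell_x(s^x)\ll L$ edges. It is the boundary of the set of sites that change side, so $|\nabla_xU|\le Cn^2/L^2$.

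After the change of variables $s\to s^x$ in the term containing $\ell_x(s^x)$, we obtain
\begin{equation}
\Big\langle\sum_x|\nabla_xU|^p\Big\rangle\le CL^{-2p}\Big\langle\sum_{x\sim\gamma}(1+\ell_x)^{2p}\Big\rangle+\text{negligible},
\end{equation}
where $x\sim\gamma$ means that $\gamma$ touches the hexagon of $x$. There are at most $CL$ such sites, and given $\gamma$ each term has bounded mean by \eqref{tail}. This proves the first bound. The second follows from the case $p=4$ by the Cauchy--Schwarz inequality, because at most $CL$ terms are nonzero.
\end{proof}

The spectral theorem gives $\tau\,\Gamma(0)=\sup_f\av{f;M}^2/\cE(f,f)$. For $f=U$, Lemma~\ref{energy} gives $\cE(U,U)\le CL^{-3}$, while $\av{U;M}$ has a positive limit by Proposition~\ref{static}(b). Since $\Gamma(0)\le1$, we conclude that $\tau\ge cL^3$.

\subsection{An exact identity for the boundary magnetization}\label{identitysec}

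In this subsection and in the next two we set $h=0$, which suffices for the upper bound on $\texp$. Let $s_E,s_W,s_N,s_S$ be the four neighbors of $s_x$, with $E$ on the side of the plus wall. Let $\bar s_x=\tanh\beta(s_E+s_W+s_N+s_S)$ be the mean of $s_x$ given all other spins, and let $\partial_xf=-\frac12s_x\nabla_xf$. The function $\partial_xf$ does not depend on $s_x$, and it is nonnegative if $f$ is increasing. Define
\begin{equation}
B=\sum_y\big(s_{(1,y)}+s_{(L,y)}\big),\qquad\theta=\tanh2\beta<1 .
\end{equation}

\begin{lemma}\label{identity}
For every function $f$ of the spins,
\begin{equation}\label{ward}
(1-\theta)\av{f;B}=\sum_{x\in\Lambda}\av{(s_E-s_W)(1-\bar s_x^2)\,\partial_xf}.
\end{equation}
\end{lemma}

\begin{proof}
If $s_E\ne s_W$, then $\bar s_x=\tanh\beta(s_N+s_S)=\frac\theta2(s_N+s_S)$. For $0\le j\le L$ put
\begin{equation}
\Theta_j=\sum_ys_{(j+1,y)}\Big[s_{(j,y)}-\frac\theta2\big(s_{(j,y+1)}+s_{(j,y-1)}\big)\Big].
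\end{equation}
By periodicity in $y$, this expression is symmetric under the exchange of the columns $j$ and $j+1$. The sum of $(s_E-s_W)(s_x-\bar s_x)$ over column $j$ is therefore $\Theta_j-\Theta_{j-1}$. Summing over $j$ and inserting the wall spins gives
\begin{equation}\label{pointwise}
\sum_{x\in\Lambda}(s_E-s_W)(s_x-\bar s_x)=\Theta_L-\Theta_0=(1-\theta)B .
\end{equation}
Now multiply by $f$ and average. Given the other spins, the mean of $f\,(s_x-\bar s_x)$ is $(1-\bar s_x^2)\partial_xf$. Taking $f=1$ shows that $\av B=0$, and \eqref{ward} follows.
\end{proof}

The bulk cancellation in \eqref{pointwise} is the one that makes the Gibbs measure stationary for the directed, irreversible Ising dynamics of K\"unsch \cite{Kunsch,GB}. We use its boundary terms, which for OFBC add up to an increasing function.

The identity has two consequences. First, $\cE(f,M)=2L^{-2}\sum_x\av{w_x\partial_xf}$, so that
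\begin{equation}\label{first}
\av{f;B}\le CL^2\,\cE(f,M)\qquad\text{for every increasing }f .
\end{equation}

Second, take $f=s_x$ with $x$ in column $j$. Given the spins of that column, the conditional mean of $s_E-s_W$ is nonnegative. Indeed, if $2j\le L+1$, condition also on column $2j$. The system between columns $j$ and $2j$ is then the mirror image of the one between $0$ and $j$, with larger boundary spins, and FKG applies. The case $2j>L+1$ is symmetric. When $s_E\ne s_W$, the factor $1-\bar s_x^2$ equals $1-\frac14\theta^2(s_N+s_S)^2\ge1-\theta^2$, which depends only on column $j$. Hence
\begin{equation}\label{second}
\av{s_x;B}\ge(1+\theta)(m_{j+1}-m_{j-1})\ge0 .
\end{equation}

\subsection{Correlations between the walls and the bulk}

Let $f$ and $g$ be increasing, and condition on a single spin $s_x$. Their conditional covariance is nonnegative by FKG, and their conditional means are affine in $s_x$. Therefore
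\begin{equation}\label{chain}
\av{f;g}\ge\frac{\av{f;s_x}\av{s_x;g}}{\av{s_x;s_x}}\ge\av{f;s_x}\av{s_x;g}.
\end{equation}
This will control the central columns. Near the walls we need a further inequality, whose proof combines duplicated spins \cite{Lebowitz} with a folding of the lattice \cite{MMS}.

\begin{lemma}\label{harnack}
Let $b=(1,0)$, $x=(j,0)$ and $v=(k,0)$, with $1\le j\le k\le L$. Then
\begin{equation}
\av{s_b;s_x}\ge-\tfrac12\,m_j\,\av{s_b;s_v}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Folding.} Let $\alpha(s)\ge0$ be an increasing function that vanishes unless $b$ and $v$ are joined in $\Lambda$ by a nearest-neighbor path of plus spins. We claim that
\begin{equation}\label{fold}
\av{\alpha\,s_x}\ge0 .
\end{equation}
Identify each site with its image under $y\to-y$. This folds $\Lambda$ onto a planar rectangle, with $b,x,v$ in this order on its bottom side. Condition on the set $\Sigma$ of sites whose spin equals that of their image, and on all spins outside $\Sigma$. The set $\Sigma$ contains the walls and the row $y=0$. The energy of a bond leaving $\Sigma$ cancels that of its mirror image. The spins in $\Sigma$ thus form a ferromagnet on a subgraph of the folded rectangle, with no field other than the walls.

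Condition further on the FK clusters of this ferromagnet. There are three cases.
\begin{itemize}
\item If $x$ is connected to the right wall, then $\alpha s_x=\alpha\ge0$.
\item If $x$ is connected to neither wall, its cluster has a fair sign, independent of the other signs. As $\alpha$ is increasing, the conditional mean of $\alpha s_x$ is nonnegative.
\item If $x$ is connected to the left wall, the rectangle contains a path from $x$ to that wall along which both preimages of every site are minus. By planarity this path meets the projection of any path from $b$ to $v$. Hence $\alpha=0$.
\end{itemize}
This proves \eqref{fold}.

\emph{Duplication.} Let $s,s'$ be independent Gibbs configurations and $\eta=(s-s')/2$, so that $\E\,\eta_b\eta_x=\frac12\av{s_b;s_x}$. Given $s+s'$, the nonzero $\eta$'s form a zero-field Ising model with coupling $2\beta$ and free boundary. Its FK clusters are obtained by opening, independently with probability $1-e^{-4\beta}$, each bond whose endpoints have equal nonzero $\eta$. Writing $\leftrightarrow$ for connection within $\{\eta\neq0\}$, we get
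\begin{equation}
{\rm Prob}(b\leftrightarrow x)=\tfrac12\av{s_b;s_x},\qquad {\rm Prob}(b\leftrightarrow v)=\tfrac12\av{s_b;s_v}.
\end{equation}
Let $\mathcal A$ be the event that $b\leftrightarrow v$ and $\eta_b=1$. The clusters have independent fair signs, so
\begin{equation}\label{dup}
{\rm Prob}(\mathcal A)=\tfrac14\av{s_b;s_v},\qquad
\E[1_{\mathcal A}\eta_x]=\tfrac12{\rm Prob}(b\leftrightarrow v,\ b\leftrightarrow x)\le\tfrac14\av{s_b;s_x}.
\end{equation}
Given $s$ and $s'$, the probability of $\mathcal A$ is that of a percolation path from $b$ to $v$ inside $\{s=+1,\ s'=-1\}$. It is increasing in $s$ and decreasing in $s'$. Thus $\E[1_{\mathcal A}s_x]\ge0$ by \eqref{fold}, and $\E[1_{\mathcal A}s'_x]\le m_j\,{\rm Prob}(\mathcal A)$ by FKG. It follows that $\E[1_{\mathcal A}\eta_x]\ge-\frac12m_j\,{\rm Prob}(\mathcal A)$. Comparison with \eqref{dup} proves the lemma.
\end{proof}

We can now show that, for every $y$,
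\begin{equation}\label{wallbulk}
\av{s_{(1,y)};s_{(j,y)}}\ge cL^{-2},\qquad 1\le j\le4L/5 .
\end{equation}
Sum \eqref{second} over $L/3\le j\le2L/3$. By Proposition~\ref{static}(c), the sum of the differences $m_{j+1}-m_{j-1}$ tends to $4m_0/3$. Some site $v$ in these columns therefore has $\av{s_v;B}\ge c/L$, and some site $b$ next to a wall has $\av{s_b;s_v}\ge c/L^2$.

The measure is invariant under rotations of the cylinder, and under $j\to L+1-j$ combined with spin reversal. We may thus take $b=(1,y)$ for any $y$. Eq.~\eqref{chain} at the site $v$ and Proposition~\ref{static}(c) then give \eqref{wallbulk} for $L/5\le j\le4L/5$.

For $j<L/5$, the monotonicity $m_{j-1}\le m_{j+1}$ in \eqref{second} and Proposition~\ref{static}(c) give $m_j\le-c$. Lemma~\ref{harnack} with $k=\lfloor L/2\rfloor$ completes the proof of \eqref{wallbulk}.

\subsection{The dynamic exponent $z$}

Let $f$ be increasing. By \eqref{chain} and \eqref{wallbulk}, every site in the left half of the lattice satisfies
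\begin{equation}
\av{f;s_{(j,y)}}\le CL^2\av{f;s_{(1,y)}} .
\end{equation}
The same holds in the right half, with $s_{(L,y)}$ in place of $s_{(1,y)}$. Averaging over the sites and using \eqref{first}, we obtain
\begin{equation}\label{poincare}
\av{f;M}\le CL\av{f;B}\le CL^3\,\cE(f,M).
\end{equation}
Covariance bounds for increasing functions are used in a related way, for a different Markov chain, in Ref.~\cite{FGZ}.

The slowest mode can be chosen increasing \cite{Nacu}. Indeed, increasing functions span all functions, so some increasing $g$ has a nonzero projection $f$ on the eigenspace of the gap. This projection is the limit of $e^{t/\texp}(P_tg-\av g)$ as $t\to\infty$, and is increasing because $P_t$ preserves the order. For this $f$ we have
\begin{equation}
\av{f;M}=\texp\,\cE(f,M),
\end{equation}
and $\cE(f,M)>0$ because $f$ is increasing and not constant. Eq.~\eqref{poincare} gives $\texp\le CL^3$, and Theorem~\ref{exponent} is proved.

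\subsection{Reduction to the interface coordinate}

We restore the field $h=r_1/L^2$ and turn to Theorem~\ref{dfss}. The first step is to show that, on the scale $\tau(L)$, an equilibrium configuration influences the future only through $U$. Let $\xi^u(t)$ be the evolution started from $\xi^u$, with the convention $\xi^u=\xi^{\pm1}$ for $\pm u>1$.

\begin{lemma}\label{sandwich}
Let $s(0)$ be an equilibrium configuration, $U=U(s(0))$ and $t_*=\sqrt L$. For every $\delta>0$, with probability tending to one,
\begin{equation}
\xi^{U-\delta}(t_*)\le s(t_*)\le\xi^{U+\delta}(t_*).
\end{equation}
\end{lemma}

\begin{proof}
We prove the second inequality; the first is symmetric. Condition on the initial interface, which we may assume to lie within $\delta L/8$ of column $j_0=L(1-U)/2$. Outside an event of negligible probability, no chain of successive clock rings at neighboring sites covers a distance $\delta L/10$ in time $t_*$.

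A site $x$ to the right of column $j_0-\delta L/4$ is far from the minus spins of $\xi^{U+\delta}$ in $\Lambda$. Hence $\xi_x^{U+\delta}(t_*)=\xi^1_x(t_*)\ge s_x(t_*)$.

Any other site $x$ lies in $\Lambda_-$, far from $\gamma$. Choose a square $R\subset\Lambda_-$ of side $\ell=\lceil\ln^2L\rceil$ that contains $x$ at distance at least $\ell/3$ from $\Lambda\setminus R$. The square may touch the wall. Up to time $t_*$, the spin $s_x$ follows the stationary dynamics in $\Lambda_-$ with frozen minus boundary. By \eqref{mixing}, applied in $\Lambda_-$,
\begin{equation}
\E\,s_x(t_*)\le\av{s_x}_R^-+\text{negligible}.
\end{equation}
On the other hand, $\xi^{-1}(t)$ dominates the dynamics in $R$ with minus boundary, started from all minus. By (II) and comparison of Dirichlet forms, the inverse gap of the latter is $\tau_R\le C\ell^{C\ln\ell}=L^{o(1)}$. Its total variation distance from equilibrium at time $t_*$ is at most $\exp(C\ell^2-t_*/\tau_R)$, which is negligible. Thus
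\begin{equation}
\E\,\xi_x^{-1}(t_*)\ge\av{s_x}_R^--\text{negligible}.
\end{equation}
Since $s(t_*)\ge\xi^{-1}(t_*)$, the two spins at $x$ coincide except with negligible probability. A union bound gives $s_x(t_*)=\xi_x^{-1}(t_*)\le\xi_x^{U+\delta}(t_*)$ at all these sites.
\end{proof}

Next we compare different steps. For $u\le u'$ we have $\xi^u(t)\le\xi^{u'}(t)$. Moreover, $\xi^u$ is the translate of $\xi^{u'}$ by $k$ columns to the right, with $2k/L\le u'-u+2/L$. The translate of $\xi^{u'}(t)$ evolves like a system whose two walls have both been moved $k$ columns to the right. Such a move can only lower the spins, so this translate is stochastically smaller than $\xi^u(t)$. For $F=U$ and for $F=M$, the translation lowers $F$ by at most $2k/L$. Hence, in the stochastic order,
\begin{equation}\label{shift}
F(\xi^{u'}(t))-(u'-u)-2/L\ \preceq\ F(\xi^u(t))\ \preceq\ F(\xi^{u'}(t)).
\end{equation}

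Write $r$ for $r_2$. Let $F=M$, or $F=\phi(U)$ with $\phi$ increasing and 1-Lipschitz, and set $F_r^L(u)=P_{r\tau(L)}F(\xi^u)$. By \eqref{shift},
\begin{equation}\label{lip}
0\le F^L_r(u')-F^L_r(u)\le u'-u+2/L .
\end{equation}
The order in Lemma~\ref{sandwich} persists at later times. Thus $P_{r\tau(L)}F$ lies between $F_r^L(U-\delta)$ and $F_r^L(U+\delta)$, up to a bounded error that tends to zero in probability. As $\delta$ is arbitrary,
\begin{equation}\label{closure}
\big\langle[P_{r\tau(L)}F-F^L_r(U)]^2\big\rangle\to0\qquad\text{for every }r>0 .
\end{equation}
By linearity this extends to all Lipschitz $\phi$.

\subsection{The limiting diffusion}

\emph{Existence along subsequences.} By \eqref{lip} and the Arzel\`a--Ascoli theorem, any sequence of sizes has a subsequence along which
\begin{equation}
P_{r\tau(L)}[\phi(U)](\xi^u)\to Q_r\phi(u)
\end{equation}
uniformly in $u$, for all Lipschitz $\phi$ and all rational $r>0$. Here $Q_r$ is a Markov kernel that maps Lipschitz functions to Lipschitz functions. We choose one subsequence for both the given $r_1$ and $r_1=0$.

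The spectral theorem gives $\av{(P_tF-P_{t'}F)^2}\le|t-t'|\,\cE(F,F)$, and $\tau(L)\cE(U,U)\le C$ by Theorem~\ref{exponent} and Lemma~\ref{energy}. Together with \eqref{lip}, \eqref{closure} and the positivity of $\rho$, this extends the convergence to all real $r>0$. Iterating \eqref{closure} shows that $Q_r$ is a semigroup, and that the equilibrium process $U(r\tau(L))$ converges in finite-dimensional distributions to the Markov process with kernels $Q_r$ and stationary density $\rho$. Reversibility passes to the limit.

\emph{Size of the increments.} Let $\Delta_r^u$ be the displacement in time $r$ of the limit process started at $u$. We use the forward--backward decomposition of Lyons and Zheng \cite{LZ}. In equilibrium $U(t)-U(0)=(N_t-\hat N_t)/2$, where $N$ is the martingale part of $U$ and $\hat N$ is that of the time-reversed path. The two have the same law. The Burkholder--Rosenthal inequality bounds $\E N_t^4$ by a constant times the sum of the second moment of its predictable quadratic variation and the expected sum of the fourth powers of its jumps. By Lemma~\ref{energy}, $\E[U(t)-U(0)]^4\le C(t^2L^{-6}+tL^{-7})$. Hence
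\begin{equation}\label{fourth}
\int\rho(u)\,\E(\Delta^u_r)^4\,du\le Cr^2 .
\end{equation}
In particular, $Q_r$ is strongly continuous on $L^2(\rho)$.

\emph{The diffusion coefficient is constant.} By \eqref{shift}, $\Delta_r^u$ is stochastically decreasing in $u$. By the monotone coupling, it is stochastically increasing in $r_1$. Its mean $d_r(u)$ is thus decreasing in $u$. For a Lipschitz function $\psi$, reversibility and \eqref{fourth} give
\begin{equation}
\Big|\int\rho\,\psi\,d_r\,du\Big|=\frac12\Big|\int\rho\;\E\big\{[\psi(u+\Delta_r^u)-\psi(u)]\,\Delta_r^u\big\}\,du\Big|\le C_\psi\,r .
\end{equation}
Take $\psi\ge0$ supported within $\epsilon$ of either endpoint. Since $d_r$ is monotone, we get $|d_r(u)|\le C_\epsilon r$ for $|u|\le1-\epsilon$.

Two stochastically ordered variables can be coupled so that their mean distance equals the difference of their means. For $|u|\le1-\epsilon$ we can therefore couple $\Delta_r^u$, within mean distance $C_\epsilon r$, to the displacement $\Delta_r^*$ at $u=0$ and $r_1=0$. The function $\chi(x)=\min(x^2,\sqrt r)$ is $2r^{1/4}$-Lipschitz, so
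\begin{equation}
\E\chi(\Delta^u_r)=a_r+O_\epsilon(r^{5/4}),\qquad a_r\equiv\E\chi(\Delta_r^*).
\end{equation}
By \eqref{fourth}, replacing $\chi(x)$ by $x^2$ costs $O(r^{3/2})$ in $L^1(\rho)$, and the region $|u|>1-\epsilon$ contributes at most $C\sqrt\epsilon\,r$ to $\int\rho\,\E(\Delta_r^u)^2du$. Also, $a_r/r$ is bounded as $r\to0$. Let $D$ be a limit point of $a_r/(2r)$; it does not depend on $r_1$. For smooth $\phi$, Taylor's formula and \eqref{fourth} show that the Dirichlet form of $Q_r$ is
\begin{equation}\label{form}
\lim_{r\to0}\frac1{2r}\int\rho\;\E[\phi(u+\Delta_r^u)-\phi(u)]^2du=D\int\rho\,(\phi')^2du .
\end{equation}
The limit on the left exists by the spectral theorem, so it may be computed along the sequence that defines $D$.

The form is closed, so \eqref{form} extends to Lipschitz $\phi$. The Lipschitz functions are dense in $L^2(\rho)$ and invariant under $Q_r$, hence they are a core for the form. Therefore $Q_r$ is the semigroup of the reflected diffusion with generator $D(d^2/du^2+\omega\,d/du)$.

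\emph{Normalization.} Take $r_1=0$. Theorem~\ref{exponent} gives $\Gamma(r\tau(L))\le\Gamma(0)e^{-cr}$. By dominated convergence and the definition of $\tau(L)$, the integrated autocorrelation time of $u$ in the limit process equals one. In particular $D>0$. To compute this time, solve $-D\psi''=u$ with $\psi'(\pm1)=0$, which gives $\psi'=(1-u^2)/(2D)$. Then
\begin{equation}
1=\frac{\int\rho\,u\,\psi\,du}{\int\rho\,u^2du}=3D\int\rho\,(\psi')^2du=\frac2{5D}.
\end{equation}
Thus $D=2/5$ for every subsequence, and the whole sequence converges. Since $M-m_0U\to0$ in mean square, Theorem~\ref{dfss}(a) follows.

The same fact and \eqref{closure} show that $M_r^L(U)-m_0\,\E[Y(r)\mid Y(0)=U]\to0$ in mean square. By \eqref{lip} and the positivity of $\rho$, the convergence is uniform in the starting point. This proves Theorem~\ref{dfss}(b).

\subsection{Dynamic scaling functions}

Set $E_n=\pi^2n^2+\omega^2$ for $n\ge1$. The nonconstant eigenfunctions of \eqref{generator} have eigenvalues $-E_n/10$ and are
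\begin{equation}
\phi_n(u)=e^{-\omega u/2}\Big[\cos\frac{\pi n(u+1)}2+\frac\omega{\pi n}\sin\frac{\pi n(u+1)}2\Big].
\end{equation}
Direct integration gives
\begin{equation}
\int_{-1}^1\phi_n^2\,e^{\omega u}du=\frac{E_n}{\pi^2n^2},\qquad
\int_{-1}^1u\,\phi_n\,e^{\omega u}du=-\frac{4e^{-\omega/2}[1-(-1)^ne^\omega]}{E_n}.
\end{equation}
Expanding $u$ in this basis, we find from Theorem~\ref{dfss}(b) the relaxation from the all-minus configuration,
\begin{equation}\label{relax}
\frac{\E M(t)}{m_0}\to\coth\omega-\frac1\omega-\sum_{n\ge1}\frac{4\pi^2n^2[1-(-1)^ne^\omega]}{E_n^2}\,e^{-E_nr_2/10},
\end{equation}
and from Theorem~\ref{dfss}(a) the equilibrium autocorrelation function,
\begin{equation}\label{auto}
\frac{\Gamma(t)}{m_0^2}\to\frac{16\,\omega}{\sinh\omega}\sum_{n\ge1}\frac{\pi^2n^2[\cosh\omega-(-1)^n]}{E_n^3}\,e^{-E_nr_2/10}.
\end{equation}
At the transition point the latter reduces to
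\begin{equation}\label{autozero}
\frac{\Gamma(t)}{\Gamma(0)}\to\frac{96}{\pi^4}\sum_{n\ \rm odd}\frac{e^{-\pi^2n^2r_2/10}}{n^4}.
\end{equation}
Unlike the two-level dynamics found with periodic and open boundaries \cite{PV,Fontana}, the relaxation involves infinitely many modes on the same time scale.

\section{Conclusions}\label{conclusions}

We have solved the DFSS problem for the 2D Ising model with OFBC throughout the low-temperature phase. The integrated and exponential autocorrelation times are both of order $L^3$. For the dynamics considered here, a fitted value such as $z=2.77(4)$ can therefore only be an effective exponent.

On this time scale the magnetization is a reflected diffusion, whose drift is tied to its diffusion coefficient by the Einstein relation. Once time is measured in units of $\tau(L)$, the scaling functions \eqref{langevin}, \eqref{relax} and \eqref{auto} contain no free parameter. They are the same for the Metropolis and heat-bath rules, and depend on the temperature only through $\omega=\beta m_0hL^2$.

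Some questions remain open. We have not shown that the amplitude $\tau(L)/L^3$ converges, and we have not estimated the corrections to scaling. The proofs concern updates in random order, and do not cover sweeps in a fixed order. It would also be interesting to find an analogue of the identity \eqref{pointwise} for the thermal FOTs of Potts models, where the numerical results of Ref.~\cite{PanV} point to the same exponent.

\appendix
\section{Contour estimates}\label{app}

We prove Lemma~\ref{contours} by adapting the random-line and skeleton method of Pfister and Velenik \cite{PfV} to the cylinder.

\emph{Part (a).} Up to normalization, $Z(G)$ is the high-temperature expansion of an Ising model with spins $\sigma$ on the vertices of $G$ and couplings $\tanh J_e=W(e)$. Writing $\sigma_e$ for the product of the spins at the ends of $e$, we have
\begin{equation}
\frac{Z(G)}{Z(G\setminus\lambda)}=\Big\langle\prod_e[1+W(e)\sigma_e]\Big\rangle_{G\setminus\lambda}.
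\end{equation}
The product runs over the edges of $G$ that touch $\lambda$, and the spins on $\lambda$ are free. By Griffiths' inequalities the right side increases with $G$. This proves (a).

\emph{Skeletons.} Locate each triangle at the center of its plaquette. The same expansion shows that the sum of $q_G$ over the self-avoiding paths from $v$ to $v'$ is at most $\av{\sigma_v\sigma_{v'}}_G$. A box of side smaller than $L-1$ embeds in the plane, and contracting the edges of weight one gives the square lattice at $\beta^*$. By (a), Griffiths' inequality and (I), for any such box
\begin{equation}\label{piece}
\sum_{\lambda:\,v\to v',\ \lambda\subset\text{box}}q_G(\lambda)\le e^{-\|v'-v\|}.
\end{equation}
Note that $\|v\|\ge\beta\kappa|v|_\infty$, by symmetry and convexity.

Fix $\epsilon\in(0,1)$ and a large integer $K$, and let $L>4K$. Follow an oriented cycle $\lambda$ from one of its vertices $v_0$. Let $v_i$ be the first vertex after $v_{i-1}$ at sup-distance $K$ from it, and end with $v_n=v_0$ when the cycle closes. Define
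\begin{equation}
\mathcal T(\lambda)=\sum_{i=1}^n\|v_i-v_{i-1}\|,
\end{equation}
where the increments are lifted to the plane. Let $\lambda_i$ be the piece that starts at $v_{i-1}$ and stops just before $v_i$. The pieces are vertex-disjoint, and the edges between them have weight at most one. Telescoping the partition functions gives
\begin{equation}
q_G(\lambda)\le\prod_{i=1}^nq_{G\setminus(\lambda_1\cup\dots\cup\lambda_{i-1})}(\lambda_i).
\end{equation}
Sum over the pieces from the last to the first, using \eqref{piece}. The cycles with a given skeleton $(v_0,\dots,v_n)$ then have total weight at most $C^ne^{-\mathcal T}$, with $C$ independent of $K$. For $0<i<n$ there are at most $16K$ choices of $v_i$. Choosing $K$ so that $16CKe^{-\epsilon\beta\kappa K}\le1/2$, we obtain
\begin{equation}\label{skeleton}
\sum_{\lambda\ni v_0}q_G(\lambda)\,e^{(1-\epsilon)\mathcal T(\lambda)}\le2C .
\end{equation}

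\emph{Part (b).} Each piece has at most $2(2K+1)^2$ vertices, and $n-1\le\mathcal T/(\beta\kappa K)$. The length of $\lambda$ is thus at most $C_K(1+\mathcal T)$, and (b) follows from \eqref{skeleton} with $\epsilon=1/2$.

\emph{Part (c).} Start a winding cycle of width at least $\delta L$ from a leftmost vertex, oriented so that its total displacement is $(0,L)$. For large $L$, some skeleton point has displacement $(a,a')$ with $a\ge\delta L/2$. By the triangle inequality and reflection symmetry,
\begin{equation}
\mathcal T\ge\|(a,a')\|+\|(a,L-a')\|\ge\|(2a,L)\|\ge L\,\|(\delta,1)\| .
\end{equation}
Strict convexity gives $\|(\delta,1)\|>\beta\kappa$. Apply \eqref{skeleton} with $\epsilon$ small, and sum over the $O(L^2)$ starting vertices.

\emph{Part (d).} In the FK representation of the system with equal walls, wired together, $\zeta_{L+1}$ is the probability that no open path joins the two walls. This event occurs if a closed walk of open dual bonds winds once around the middle of the cylinder.

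Fix $\epsilon>0$. By (I) and planar duality, there are a distance $K$ and a finite box with the following property. Under the wired FK measure in the box, two dual sites at vertical distance $K$ are joined by open dual bonds inside the box with probability at least $e^{-(\beta\kappa+\epsilon)K}$. By comparison of boundary conditions, this bound also holds for each translate of the box in the middle of the cylinder. Concatenate $\lfloor L/K\rfloor$ such connections and open the fewer than $K$ remaining dual bonds. The FKG inequality gives $\zeta_{L+1}\ge c_Ke^{-(\beta\kappa+\epsilon)L}$, which proves (d).

\begin{thebibliography}{99}
\bibitem{PF} V. Privman and M. E. Fisher, J. Stat. Phys. {\bf 33}, 385 (1983).
\bibitem{PVreview} A. Pelissetto and E. Vicari, \emph{Scaling behaviors at quantum and classical first-order transitions}, arXiv:2302.08238.
\bibitem{CGMS} F. Cesi, G. Guadagni, F. Martinelli and R. H. Schonmann, J. Stat. Phys. {\bf 85}, 55 (1996).
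\bibitem{PV} A. Pelissetto and E. Vicari, \emph{Dynamic finite-size scaling at first-order transitions}, arXiv:1705.03198.
\bibitem{Fontana} P. Fontana, \emph{Scaling behavior of Ising systems at first-order transitions}, arXiv:1903.01513.
\bibitem{PanV} H. Panagopoulos and E. Vicari, \emph{Off-equilibrium scaling behaviors across first-order transitions}, arXiv:1508.02503.
\bibitem{BBB} K. Brendel, G. T. Barkema and H. van Beijeren, \emph{Magnetization reversal times in the 2D Ising model}, arXiv:cond-mat/0210370.
\bibitem{MT} Y. Masumoto and S. Takesue, Phys. Rev. E {\bf 97}, 052141 (2018).
\bibitem{CMT} P. Caputo, F. Martinelli and F. L. Toninelli, Commun. Math. Phys. {\bf 311}, 157 (2012).
\bibitem{LMST} E. Lubetzky, F. Martinelli, A. Sly and F. L. Toninelli, J. Eur. Math. Soc. {\bf 15}, 339 (2013).
\bibitem{GG} S. Ganguly and R. Gheissari, \emph{Polynomial mixing for 2D Ising with plus boundary conditions}, arXiv:2611.31180.
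\bibitem{FV} S. Friedli and Y. Velenik, \emph{Statistical Mechanics of Lattice Systems} (Cambridge University Press, 2017).
\bibitem{Grimmett} G. Grimmett, \emph{The Random-Cluster Model} (Springer, 2006).
\bibitem{MW} B. M. McCoy and T. T. Wu, \emph{The Two-Dimensional Ising Model} (Harvard University Press, 1973).
\bibitem{PfV} C.-E. Pfister and Y. Velenik, Commun. Math. Phys. {\bf 204}, 269 (1999).
\bibitem{CIV} M. Campanino, D. Ioffe and Y. Velenik, Probab. Theory Relat. Fields {\bf 125}, 305 (2003).
\bibitem{Spohn} H. Spohn, J. Stat. Phys. {\bf 71}, 1081 (1993).
\bibitem{BM} T. Bodineau and F. Martinelli, J. Stat. Phys. {\bf 109}, 207 (2002).
\bibitem{Kunsch} H. R. K\"unsch, Z. Wahrsch. Verw. Gebiete {\bf 66}, 407 (1984).
\bibitem{GB} C. Godr\`eche and A. J. Bray, \emph{Nonequilibrium stationary states and phase transitions in directed Ising models}, arXiv:0911.4011.
\bibitem{Lebowitz} J. L. Lebowitz, Commun. Math. Phys. {\bf 35}, 87 (1974).
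\bibitem{MMS} A. Messager and S. Miracle-Sol\'e, J. Stat. Phys. {\bf 17}, 245 (1977).
\bibitem{FGZ} W. Feng, H. Guo and Y. Zhang, \emph{An $\widetilde O(n^2)$-time sampler for zero-field ferromagnetic Ising models}, arXiv:2609.26197.
\bibitem{Nacu} \c{S}. Nacu, Probab. Theory Relat. Fields {\bf 127}, 177 (2003).
\bibitem{LZ} T. J. Lyons and W. Zheng, Ast\'erisque {\bf 157--158}, 249 (1988).
\end{thebibliography}

\end{document}
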